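\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title[Singular representations of the Siegel modular group]
{The singular unitary representations of the Siegel modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We carry Howe's theory of rank from the metaplectic group
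$G=\Mp_{2n}(\R)$ to its lattice $\Gamma=\Mp_{2n}(\Z)$, and classify the
unitary representations of $\Gamma$, of finite or infinite dimension, whose
rank is less than $n$. An irreducible one is either the tensor product of a
singular representation of $G$ with a representation of finite image, or is
induced from the stabilizer of a rational subspace $Y$. In the second case
the inducing representation agrees, on a lattice in the Lie group fixing $Y$,
with a representation of that Lie group. The data are unique. We also prove a
purity theorem for arbitrary unitary representations of $\Gamma$, and show
that the representations of rank at most $k$ form an open subset of the
unitary dual of $\Gamma$ for every $k\le n-2$. Thus smallness forces
superrigidity for infinite-dimensional representations of a lattice in a
simple group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

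\section{Introduction}

\subsection{Background}

Howe \cite{Ho1} measures the size of a unitary representation of
$G=\Mp_{2n}(\R)$ by restricting it to the unipotent radical $N$ of the Siegel
parabolic. The characters of $N$ are quadratic forms, and those which occur
in an irreducible representation all have one rank $k$. The representation is
\emph{singular} if $k<n$. The theory was extended to the other classical
groups by Li \cite{Li2} and Scaramuzzi \cite{Sc}, to exceptional groups by
Salmasian \cite{Sa}, and to finite classical groups by Gurevich and Howe
\cite{GH}. Its purpose is classification, and it has two model results.
Singular representations of $G$ are theta lifts \cite{Ho1,Li1,Li2}, and
singular automorphic forms come from theta series \cite{Fr,Ho2,Li3}.

Both results concern special representations of the lattice
$\Gamma=\Mp_{2n}(\Z)$: those restricted from $G$, and those of finite image,
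which serve as multiplier systems. We ask for all the small unitary
representations of $\Gamma$. The whole unitary dual of $\Gamma$ cannot be
classified, since $\Gamma$ is not of type I \cite{Th}. Rigidity theorems for
higher rank lattices are known for finite-dimensional representations
\cite{BMS} and for characters \cite{Be,BH}. In infinite dimension, Cowling and
Steger \cite{CS} showed that irreducible representations outside the discrete
series stay irreducible on a lattice, and Bekka and Kalantar \cite{BK} proved
rigidity properties of certain induced representations. For irreducible
lattices in \emph{products}, Shalom \cite{Sh} gave a criterion for a
subrepresentation to extend to the ambient group. We know of no earlier
theorem which recognizes, from its size alone, an infinite-dimensional
representation of a lattice in a simple group.

Here is our result. Define the rank of a unitary representation $\sigma$ of
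$\Gamma$ to be the least rank that occurs in
$\Ind_\Gamma^G(\sigma\otimes F)$, where $F$ runs over the representations of
finite image. So $\sigma$ has rank less than $n$ when, at some level, there
are singular square integrable automorphic sections with multiplier system
$\sigma$. We prove that the irreducible representations of rank $k<n$ are
exactly the following.
\begin{itemize}
\item[I.] The products $\pi|_\Gamma\otimes F$, where $\pi$ is an irreducible
representation of $G$ of rank $k$ and $F$ is irreducible of finite image.
\item[II.] The representations induced from the stabilizer of a subspace
$Y\subset\Q^{2n}$ of dimension $m>0$, where the inducing representation is
irreducible and virtually extends to a representation of rank $k-2m$ of the
Lie group fixing $Y$ pointwise.
\end{itemize}
This covers the whole singular range for every $n\geq2$. For $k\le n-2$ the
list is stable under perturbation: an irreducible representation of $\Gamma$
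which is close to one of its members in the Fell topology is again on the
list, with rank at most $k$. Precise statements are in
Section~\ref{statements}. Representations of $\Sp_{2n}(\Z)$ are included as a
special case. We do not treat other arithmetic groups.

From the purity theorems of Howe and Salmasian we borrow the plan of
analysing a representation on two parabolic subgroups and comparing the
results on their intersection. Their main tools, the Stone--von Neumann
theorem and Mackey's analysis of finitely many orbits, fail for discrete
groups. In their place we use the rigidity of $\SL_2(\Z)$-invariant states on
noncommutative tori, the irrational two-dimensional case of which is due to
Bambozzi, Murro and Pinamonti \cite{BMP}. It shows that the Fourier
coefficients of a singular automorphic section are arithmetic in some
directions and homogeneous in the others. The homogeneous directions produce
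an action of a Lie group. Bounded generation \cite{Ta} then shows that the
arithmetic directions produce a profinite action.

Section 2 recalls the Weil representation and proves the result on invariant
states. Section 3 constructs the representations I and II, which we call
standard. Section 4 studies Fourier coefficients. The main theorems are stated
and proved in Section 5, and Section 6 compares them with the older theory.

\subsection{Notation}

Throughout, $n\ge2$, Hilbert spaces are separable, and representations are
continuous and unitary. We write $\mathbf e(t)=e^{2\pi it}$. Let
$e_1,\dots,e_n,f_1,\dots,f_n$ be the standard symplectic basis of $\Q^{2n}$.
Subspaces of the symplectic space are rational unless called real, and a
subscript $\R$ denotes the real span. Let $G$ be the metaplectic double cover
of $\Sp_{2n}(\R)$ and $\Gamma$ the inverse image of $\Sp_{2n}(\Z)$.

The Lie algebra of $G$ is $\Sym^2(\R^{2n})$, and $e^2$ generates a
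one-parameter group $\tau_e(t)$ of lifted transvections. For an isotropic
subspace $I$ let $N_I=\exp\Sym^2(I_\R)$. Its characters are the symmetric
bilinear forms $\xi$ on $I_\R$, through
$\tau_e(t)\mapsto\mathbf e(t\xi(e,e)/2)$. If $W$ is a nondegenerate real
quadratic space, a form has \emph{type} $W$ if it is the orthogonal sum of $W$
and a zero form.

Put $X_0=\langle e_1,\dots,e_n\rangle$, $I_0=\langle e_1,\dots,e_{n-1}\rangle$
and $N=N_{X_0}$. Let $P$ be the stabilizer of $X_0$ and $\Gamma_P=\Gamma\cap P$.
Let $\Gamma_1\cong\Mp_2(\Z)$ be the subgroup attached to the plane
$\langle e_n,f_n\rangle$. For a subspace $Y$ of dimension less than $n$, let
$G_Y$ be its pointwise stabilizer in $G$. This is a connected group with Lie
algebra $\Sym^2(Y_\R^\perp)$. Put $\Gamma_Y=\Gamma\cap G_Y$, and let
$\Gamma^Y$ be the setwise stabilizer of $Y$ in $\Gamma$.

In a finite-dimensional $\Q$-vector space, $l\to0$ \emph{profinitely} means
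that $l$ eventually lies in every lattice.

\section{The Weil representation}

\subsection{The theorem of Howe and Li}

Let $V$ be a real quadratic space of dimension $k<n$, with nondegenerate form
$(\cdot,\cdot)$ and orthogonal group $O$. The Weil representation
$\omega=\omega_V$ of $G\times O$ acts on the Schwartz space $\Sch(V^n)$. We
regard $x\in V^n$ as a linear map $X_0\to V$ and write $q(x)$ for its Gram
form. Then $N$ acts at $x$ by the character $q(x)$. The group $O$ acts by
linear substitutions, and so does the Levi factor of $P$, up to scalars. The
group $\Gamma_1$ acts on the last variable only.

For $\ell\in\{n-1,n\}$ let $\Omega_\ell\subset V^\ell$ be the set of tuples
which span $V$. By Witt's theorem, $q$ makes $\Omega_\ell$ a principal
$O$-bundle over the manifold of forms of type $V$.

We say that a representation of $G$ has rank $k$, or type $V$, if its
$N$-spectral measure is carried by the forms of rank $k$, or of type $V$.
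Rank $0$ means that $G$ acts trivially.

\begin{theorem}[\cite{Ho1,Li1,Li2}]\label{HL}
Every representation of $G$ is a direct sum of a representation of rank $n$
and representations of the types $V$ with $\dim V<n$. A representation of type
$V$, with $0<\dim V<n$, is the separated completion of
$\Sch(V^n)\otimes\varrho$ for the form
$\int_O\ip{\omega(h)\phi}{\phi'}\ip{\varrho(h)u}{u'}\,dh$, for some
representation $\varrho$ of $O$.
\end{theorem}

The classification is stated in these sources for irreducible
representations, and the general case follows by direct integrals; see also
\cite{GMS} for the construction with reducible $\varrho$. In particular, a
nonzero representation of type $V$ receives a continuous $G$-map from
$\Sch(V^n)$ which does not vanish on $C_c^\infty(\Omega_n)$.

\subsection{Forms invariant under a discrete Jacobi group}

For $\lambda\in V^2=V\otimes\R^2$ let $U_\lambda$ be the Weyl operator on
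$\Sch(V)$, normalized so that $\Mp_2(\Z)$ permutes these operators by
conjugation. Thus $U_{(l,0)}$ is multiplication by $\mathbf e((l,\cdot))$, and
$U_{(0,l)}$ is the translation $D_l\phi=\phi(\cdot+l)$.

Let $\Lambda\subset V$ be a subgroup which spans $V$; it need not be discrete.
Then $M=\{l\in V:(l,\Lambda)\subset\Z\}$ is discrete, with dual group
$V/\overline\Lambda$. For $v\in V$ put
$L(v)=\{l\in\Q M:(l,v)\in\Q\}$.

\begin{proposition}\label{jacobi}
Let $R$ be a continuous linear map from $\Sch(V)$ to a Hilbert space. Suppose
that $B(\phi,\psi)=\ip{R\phi}{R\psi}$ is invariant under $\Mp_2(\Z)$ and under
$U_\lambda$ for $\lambda\in\Lambda^2$.
\begin{itemize}
\item[1.] There is a $\Lambda$-periodic Radon measure $\mu$ such that
$\|R\phi\|^2=\int|\phi|^2d\mu$ whenever the support of $\phi$ injects into
$V/M$. So $R$ extends by continuity to bounded Borel functions of rapid decay.
For a $\Q$-subspace $L\subset\Q M$ put $R_L\phi=R(1_{\{v:L(v)=L\}}\phi)$.
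\item[2.] $R_L=0$ unless $(L,L)\subset\Q$. If $R$ intertwines one of the above
operators with a unitary operator, then so does $R_L$.
\item[3.] For $\phi$ as in part 1, $\|R_LD_w\phi\|=\|R_L\phi\|$ for all
$w\in L^\perp$, and $R_LD_l\phi\to R_L\phi$ as $l\to0$ profinitely in $L$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Passage to a state.} This step is the duality between commuting
noncommutative tori \cite{Ri}. The expansion of $B$ in Weyl operators is a
tempered distribution on $V^2$, and by $\Lambda^2$-invariance it is a sum of
point masses on $M^2$. So
\begin{equation}\label{expand}
B(\phi,\psi)=\sum_{\lambda\in M^2}\Theta(U_\lambda^*)\ip{U_\lambda\phi}{\psi}
\end{equation}
for a linear functional $\Theta$ on the $*$-algebra $\mathcal A$ spanned by
these $U_\lambda$. For $b\in\mathcal A$, a change of index gives
\begin{equation}\label{expandb}
B(b\phi,b\phi)=\sum_{\lambda\in M^2}\Theta(bU_\lambda^*b^*)
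\ip{U_\lambda\phi}{\phi}.
\end{equation}
Replace $\phi$ by $U_{\lambda'}\phi$ and average over
$\lambda'\in(V/\overline\Lambda)^2$. Only the term $\lambda=0$ survives, so
$\Theta(bb^*)\ge0$. Conversely, every positive functional on $\mathcal A$
defines a continuous positive form by \eqref{expand}. Indeed, the element
$\sum\ip{U_\lambda\phi}{\phi}U_\lambda^*$ of the twisted group $C^*$-algebra
is positive, because the canonical trace is faithful and takes the value
$\ip{bb^*\phi}{\phi}\ge0$ on its product with $bb^*$.

\emph{Decomposition of the state.} Let $\dot U$ be the GNS representation of
$\Theta$, with cyclic vector $\zeta$. The group $\SL_2(\Z)$ acts on its space
and fixes $\zeta$. For $l\in M$ and primitive $e\in\Z^2$, let $p(l,e)$ be the
projection onto the span of the eigenvectors of $\dot U_{l\otimes e}$. Weyl
operators commute up to scalars, so $p(l,e)$ is central in the von Neumann
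algebra generated by $\dot U$. It is therefore determined by $p(l,e)\zeta$.

Suppose that $(l,l)$ is irrational and $e\ne\pm e'$. The powers of
$\dot U_{l\otimes e'}$ move an eigenvector of $\dot U_{l\otimes e}$ through an
orthogonal sequence, so $p(l,e)p(l,e')=0$. As $\|p(l,e)\zeta\|$ does not
depend on $e$, all the $p(l,e)$ vanish.

Suppose that $(l,l)$ is rational. Replacing $l$ by a multiple, which does not
change $p(l,e)$, we may assume that $e\mapsto\dot U_{l\otimes e}$ is a
homomorphism. The spectral measure of $\zeta$ is then a finite
$\SL_2(\Z)$-invariant measure on a $2$-torus. Its atoms have finite orbits, so
they are torsion points. Its continuous part gives no mass to a coset of a
circle subgroup, because such a coset has infinitely many images which meet
pairwise in finite sets. So $p(l,e)\zeta$ is the atomic part of $\zeta$.

In both cases $p(l)=p(l,e)$ is independent of $e$ and invariant under
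$\SL_2(\Z)$, and the spectral measure of $p(l)\zeta$ for
$\dot U_{l\otimes e}$ is carried by roots of unity. Also
$p(l)p(l')\le p(l+l')$, and $p(rl)=p(l)$ for $r\neq0$. Hence the projections
\[
p_L=\prod_{l\in M\cap L}p(l)\prod_{l\in M\setminus L}(1-p(l)),
\]
indexed by the countably many subspaces $L\subset\Q M$, have sum $1$, and
$p_L=0$ unless $(L,L)\subset\Q$. Let $\Theta_L$ be the functional defined by
the vector $p_L\zeta$, and $B_L$ the corresponding positive form. Then
$B=\sum B_L$, and each $B_L$ has the same invariance as $B$.

We claim that $\Theta_L(U_\lambda)=0$ unless $\lambda\in L^2$. Say
$\lambda=(l_1,l_2)$ with $l_2\notin L$. Invariance under a unipotent element
of $\SL_2(\Z)$ shows that
$|\ip{\dot U_{(l_2,0)}^r\dot U_\lambda p_L\zeta}{p_L\zeta}|$ is independent of
$r$. But $\dot U_{(l_2,0)}$ has continuous spectrum on the range of $p_L$, so
this number is $0$ by Wiener's lemma. The claim shows that $B_L$ is invariant
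under $D_w$ for $w\in L^\perp$.

\emph{Conclusion.} If the support of $\phi$ injects into $V/M$, only the
multiplication operators contribute to $B_L(\phi,\phi)$. So
$B_L(\phi,\phi)=\int|\phi|^2d\mu_L$, where $\mu_L$ is the periodic lift of the
spectral measure of $p_L\zeta$ on $V/\overline\Lambda$. This measure is
$L^\perp$-invariant and is carried by $\{v:(L,v)\subset\Q\}$. An element of
$\Q M\setminus L$ is not orthogonal to $L^\perp$, so $\mu_L$ is in fact
carried by $\{v:L(v)=L\}$. This proves part 1 with $\mu=\sum\mu_L$. It also
shows that $\ip{R_L\phi}{R\psi}=\ip{R_L\phi}{R_L\psi}=B_L(\phi,\psi)$, which
gives part 2 and the first assertion of part 3.

For Schwartz $\phi$ and $b=D_l-1$, equation \eqref{expandb} gives
\[
\|R_L(D_l\phi-\phi)\|^2\le\Theta_L(bb^*)\sum_\lambda|\ip{U_\lambda\phi}{\phi}|,
\]
and this tends to $0$ as $l\to0$ profinitely in $L$. The measure $\mu_L$ is
invariant under $\Lambda+L^\perp$, which contains a lattice of $L$ because
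$(L,L)\subset\Q$. So the convergence passes to Borel $\phi$ by approximation.
\end{proof}

\section{Construction of the standard representations}

In this section $Y$ is a subspace of $\Q^{2n}$ of dimension $m<n/2$.

\subsection{Good Lagrangians}

Call a Lagrangian $X$ \emph{good} for $Y$ if $X\cap Y=0$. Then $X\cap Y^\perp$
has dimension $n-m$. Call $X$ and $X'$ \emph{adjacent} if $\dim(X\cap X')=n-1$
and $(X+X')\cap Y=0$. If $X$ is good and $e\notin X+Y$, then
\[
X_e=(X\cap e^\perp)+\Q e
\]
is a good Lagrangian adjacent to $X$.

\begin{lemma}\label{lagr}
\begin{itemize}
\item[1.] Every $e\notin Y$ lies in a good Lagrangian. If $Y'\ne Y$ also has
dimension less than $n/2$, there is an $X$, good for both, with
$X\cap Y^\perp\ne X\cap Y'^\perp$.
\item[2.] Any two good Lagrangians are joined by a chain of adjacent ones.
\end{itemize}
\end{lemma}

\begin{proof}
1. If $e\notin Y\cup Y'$, a generic Lagrangian of $e^\perp/\Q e$ meets the
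images of $Y\cap e^\perp$ and $Y'\cap e^\perp$ trivially. Its preimage is good
for both. For the second assertion we may assume
$Y^\perp\not\subset Y'^\perp$, and we take $e\in Y^\perp$ outside
$Y\cup Y'\cup Y'^\perp$.

2. Suppose that the good Lagrangians $X,X'$ contain a subspace $I$ of
dimension $i<n$ with $\dim(I\cap Y^\perp)=\max(0,i-m)$. Initially $I=0$. Then
$X\cap Y^\perp\not\subset I$, so $I^\perp\not\subset X+Y$, and likewise for
$X'$. If $i<m$, then $I^\perp\cap Y\not\subset I$, so
$I^\perp\not\subset I+Y^\perp$. Choose $e\in I^\perp$ outside these two or
three subspaces. Then $X_e$, $X'_e$ and $I+\Q e$ satisfy the same hypothesis
with $i+1$ in place of $i$. After $n$ steps the two Lagrangians coincide.
\end{proof}

\subsection{Standard representations and their intertwiners}

Let $W$ have dimension $j<n-m$. A representation of $G_Y$ has \emph{type} $W$
if its $N_J$-spectral measure is carried by the forms of type $W$, where
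$J=X\cap Y^\perp$ and $X$ is good. By Witt's theorem all such $J$, rational or
real, are conjugate under $G_Y$, and the stabilizer of $J$ in $G_Y$ induces
all of $\GL(J_\R)$. So the choice of $X$ is immaterial, and the spectral
measure is absolutely continuous on the manifold of forms of type $W$.

\begin{definition}\label{standard}
A datum of degree $k<n$ is a pair $(Y,\rho)$, where $\rho$ is a nonzero
representation of $\Gamma^Y$ which agrees, on a subgroup $\Delta$ of finite
index in $\Gamma_Y$, with a representation $\tilde\rho$ of $G_Y$ of some type
$W$, and $k=2\dim Y+\dim W$. The representation $\Ind_{\Gamma^Y}^\Gamma\rho$
is called standard of degree $k$.
\end{definition}

We separate standard representations by their spectra. For $j<\dim J$, the
forms on $J_\R$ of rank at most $j$ make up an irreducible algebraic cone
$Z_j$. The translations preserving $Z_j$ form a proper $\GL(J_\R)$-stable
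subspace, which must be zero. Hence
\begin{equation}\label{cone}
Z_j+r\ne Z_j\qquad\text{for }r\ne0.
\end{equation}
For $J\subset X$, let $Z(J,j)$ be the set of forms on $X_\R$ whose restriction
to $J_\R$ lies in $Z_j$. By \eqref{cone}, distinct pairs $(J,j)$ give sets
which are not translates of each other.

Consider a vector in a representation of $\Gamma$ and its spectral measure for
$\Gamma\cap N_X$. We say that the vector has \emph{class} $(J,j)$ if this
measure is carried by the image of the rational translates of $Z(J,j)$, and
vanishes on the image of every algebraic set of smaller dimension. The vectors
of a given class form a closed subspace, preserved by intertwining operators.
Vectors of different classes have mutually singular spectral measures, so they
are orthogonal.

\begin{lemma}\label{inter}
\begin{itemize}
\item[1.] Let $\tilde\rho,\tilde\rho'$ be representations of $G_Y$ of types
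$W,W'$, and let $\Delta$ have finite index in $\Gamma_Y$. Every
$\Delta$-intertwiner between them is a $G_Y$-intertwiner.
\item[2.] Standard representations with data $(Y,\rho)$ and $(Y',\rho')$ are
disjoint if $Y'\notin\Gamma Y$. If $Y'=Y$, every intertwiner between them is
induced from an intertwiner between $\rho$ and $\rho'$.
\end{itemize}
In particular, standard representations of different degrees are disjoint, and
a nonzero subrepresentation of a standard representation is standard with the
same $Y$ and $W$.
\end{lemma}

\begin{proof}
1. Let $X$ be good and $J=X\cap Y^\perp$. If $\dim W\ne\dim W'$, the
restrictions to the lattice $\Delta\cap N_J$ are disjoint. If both dimensions
equal $j$, remove from $Z_j$ its nonzero rational translates. By \eqref{cone}
the remaining set carries both spectral measures, and it injects into the dual
of $\Delta\cap N_J$. So $\Delta\cap N_J$ and $N_J$ generate the same von
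Neumann algebra in $\tilde\rho\oplus\tilde\rho'$. The groups $N_J$ generate
$G_Y$ by Lemma \ref{lagr}.

2. A standard representation is an orthogonal sum of subspaces
$\mathcal H_Y$, indexed by a $\Gamma$-orbit of subspaces $Y$. If $X$ is good
for $Y$ and $J=X\cap Y^\perp$, the stabilizer of $Y$ in $\Gamma\cap N_X$ is
$\Gamma\cap N_J$. The spectral measure of a vector of $\mathcal H_Y$ is
therefore the lift of its spectral measure for $\Gamma\cap N_J$, with Haar
measure on the fibres. So the vector has class $(J,\dim W)$. By Lemma
\ref{lagr}, an intertwiner has no component from $\mathcal H_Y$ to
$\mathcal H'_{Y'}$ unless $Y=Y'$.
\end{proof}

Since $\Gamma_Y$ is finitely generated, we may always take $\Delta$ normal in
$\Gamma^Y$. Part 1 then gives
\begin{equation}\label{normalize}
\rho(\gamma)\tilde\rho(g)\rho(\gamma)^{-1}=\tilde\rho(\gamma g\gamma^{-1})
\qquad(\gamma\in\Gamma^Y,\ g\in G_Y).
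\end{equation}

\subsection{The rank of a standard representation}

\begin{definition}\label{rankdef}
The rank of a nonzero representation $\sigma$ of $\Gamma$ is the least $k$
such that $\Ind_\Gamma^G(\sigma\otimes F)$ has a nonzero subrepresentation of
rank $k$, for some finite-dimensional $F$ of finite image. We say that
$\sigma$ has pure rank $k$ if all its nonzero subrepresentations have rank
$k$.
\end{definition}

\begin{proposition}\label{upper}
A standard representation $\sigma$ of degree $k$ has rank at most $k$.
\end{proposition}

\begin{proof}
Write $Y^\perp=(Y\cap Y^\perp)\oplus Y_1$. The space $Y_1$ is symplectic of
dimension at least $4$, and $G_Y$ is the semidirect product of
$\Mp(Y_{1,\R})$ and a unipotent group. So the image of $\Gamma_Y$ in
$\Sp_{2n}(\Z)$ has the congruence subgroup property \cite{BMS}. Moreover, the
theta multiplier provides a subgroup of finite index in $\Gamma$ which injects
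into $\Sp_{2n}(\Z)$. Hence there is a subgroup $\Gamma'$ of finite index in
$\Gamma$ with $\Gamma'\cap G_Y\subset\Delta$.

Put $\Gamma''=\Gamma'\cap\Gamma^Y$. By \eqref{normalize}, $\rho|_{\Gamma''}$
and $\tilde\rho$ combine to a representation $\hat\rho$ of the closed group
$\mathcal G=\Gamma''G_Y$, in which $\Gamma''$ is a lattice. With
$F=\ell^2(\Gamma/\Gamma')$ we get
\[
\Ind_\Gamma^G(\sigma\otimes F)=\Ind_{\Gamma'}^G\sigma
\supset\Ind_{\Gamma''}^G\rho\supset\Ind_{\mathcal G}^G\hat\rho .
\]
The map $\mathcal Gg\mapsto J=X_{0,\R}\cap g^{-1}Y_\R^\perp$ is $N$-invariant,
and $J$ has codimension $m$ in $X_{0,\R}$ almost everywhere. Disintegrate the
last representation, restricted to $N$, along this map. In the fibre over $J$,
the $N_J$-spectrum consists of forms of type $W$. So the $N$-spectrum consists
of forms of rank at most $2m+\dim W$, and Theorem \ref{HL} applies.
\end{proof}

\section{Fourier coefficients of singular sections}\label{fourier}

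In this section $\sigma$ is a representation of $\Gamma$ on a space $H$, and
$\Ind_\Gamma^G\sigma$ has a nonzero subrepresentation of type $V$, with
$0<k=\dim V<n$. A prime on an $n$-tuple denotes its first $n-1$ entries.

\subsection{Two expansions}

Theorem \ref{HL} gives a continuous $G$-map from $\Sch(V^n)$ to the smooth
vectors of $\Ind_\Gamma^G\sigma$. Evaluation at the identity is continuous by
Sobolev's inequality, and yields a continuous $\Gamma$-map
$T^0:\Sch(V^n)\to H$. The section attached to $\phi$ is
$g\mapsto T^0\omega(g)\phi$. Since $P$ preserves $C_c^\infty(\Omega_n)$ and
$\Gamma P$ is dense in $G$, the map $T^0$ does not vanish on
$C_c^\infty(\Omega_n)$. The same holds for $T=T^0\omega(\eta)$, for a suitable
$\eta\in C_c^\infty(O)$.

For $x\in V^n$ let $\theta(x)$ be the restriction of the character $q(x)$ to
$\Gamma\cap N$. Define $\theta(x')$ in the same way, using
$\Gamma\cap N_{I_0}$. The spectral theorem for these two groups gives
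\[
H=\int^\oplus H_\theta\,d\nu(\theta)=\int^\oplus H_{\theta'}\,d\nu'(\theta'),
\qquad H_{\theta'}=\int^\oplus H_\theta\,d\nu_{\theta'}(\theta),
\]
with probability measures $\nu=\int\nu_{\theta'}\,d\nu'$. The map $\theta$ is
locally an embedding of $\Omega_\ell/O$ in a torus. So $\nu$ and $\nu'$ pull
back to Radon measures on $\Omega_n/O$ and $\Omega_{n-1}/O$.

\begin{lemma}\label{coeff}
There are measurable families of vectors $c(x)\in H_{\theta(x)}$, for
$x\in\Omega_n$, and of linear maps $R_{x'}:\Sch(V)\to H_{\theta(x')}$, for
$x'\in\Omega_{n-1}$, continuous along $O$-orbits, such that
\begin{align*}
(T\phi)(\theta)&=\sum_{Ox:\ \theta(x)=\theta}\int_O\phi(hx)c(hx)\,dh,
&&\phi\in C_c^\infty(\Omega_n),\\
(T\Phi)(\theta')&=\sum_{Ox':\ \theta(x')=\theta'}\int_OR_{hx'}\Phi(hx')\,dh,
&&\Phi\in C_c^\infty(\Omega_{n-1},\Sch(V)).
\end{align*}
They are unique up to null sets of orbits. On compact sets we have
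$\|c(x)\|\le C(Ox)$ and $\|R_{x'}\psi\|\le C(Ox')\,\mathfrak p(\psi)$, where
$C$ is square integrable and $\mathfrak p$ is a continuous seminorm.
\end{lemma}

\begin{proof}
We treat $R$; for $c$, omit the variable $\psi$. By Fourier series, $T^0$
commutes with multiplication by smooth functions of $\theta'$. Trivialize the
bundle over an open set $\mathcal U\subset\Omega_{n-1}/O$ which embeds in the
torus, and fix $\chi\in C_c^\infty(\mathcal U)$. Let $f$ be a smooth function
supported where $\chi=1$, let $g\in C_c^\infty(O)$, and let $\eta_h$ denote
the translate $\eta(\cdot\,h^{-1})$. Then
\[
T(f\otimes g\otimes\psi)=f\int_Og(h)\,T^0(\chi\otimes\eta_h\otimes\psi)\,dh .
\]
The $H$-valued function $T^0(\chi\otimes\eta_h\otimes\psi)$ is smooth in $h$
and continuous linear in $\psi$. Expand it in Fourier series in local
coordinates for $h$, and in Hermite functions for $\psi$. Locally it becomes
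$\sum_iu_i(h)\ell_i(\psi)v_i$, where the $u_i$ are continuous and uniformly
bounded, the $\ell_i$ are equicontinuous functionals, and
$\sum\|v_i\|<\infty$. Such a series can be evaluated at almost every
$\theta'$. This gives $R$ locally, with the stated bound. Uniqueness follows
by testing with a countable dense set of $f,g,\psi$, and so the local
definitions agree.
\end{proof}

Uniqueness has three consequences, valid outside null sets of orbits. First,
$c$ is equivariant for $\Gamma_P$. Second, for $\psi\in C_c^\infty(V)$,
\begin{equation}\label{Rc}
(R_{x'}\psi)(\theta)=\sum_{v:\ \theta(x',v)=\theta}\psi(v)\,c(x',v).
\end{equation}
Third, consider $\Gamma_1$ and the integral points of the unipotent radical of
the stabilizer of $I_0$. They commute with $N_{I_0}$, so they act on each
$H_{\theta'}$, and $R_{x'}$ is equivariant for them. On the fibre $\Sch(V)$
over $x'$, the second group acts by the Weyl operators of $\Lambda^2$ up to
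scalars, where $\Lambda=x'(\Z^{n-1})$. Hence Proposition \ref{jacobi} applies
to $R_{x'}$. Its measure $\mu$ is $\|c(x',v)\|^2$ times the pull-back of
$\nu_{\theta(x')}$, and \eqref{Rc} remains true for Borel $\psi$. By
periodicity, the $\mu$-measure of any unit cube is at most a constant times
$C(Ox')^2$, locally uniformly in $x'$. This bound justifies the uses of
dominated convergence in $x'$ below.

\subsection{Choice of a rational subspace}

For $x\in\Omega_n$ put
\[
L(x)=\{l\in V:(l,x_i)\in\Q\text{ for all }i\}.
\]
A $\Q$-basis of $L(x)$ is linearly independent over $\R$. The
$\Gamma_P$-translates of $\Omega_{n-1}\times V$ cover $\Omega_n$. So by
Proposition \ref{jacobi}, the form is $\Q$-valued on $L(x)$ for almost all $x$
with $c(x)\ne0$. By Witt's theorem such subspaces fall into countably many
$O$-orbits. Moreover $L(hx)=hL(x)$, the group $O$ is separable, and $c$ is
continuous along orbits. Hence there is a single $L$, with $(L,L)\subset\Q$,
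such that a set of orbits of positive measure contains points $x$ with
$L(x)=L$ and $c(x)\ne0$.

We fix this $L$. \emph{From now on we set $c(x)=0$ unless $x\in\Omega_n$ and
$L(x)=L$, and we write $R_{x'}$ for $(R_{x'})_L$.} Equation \eqref{Rc} and the
equivariance properties are preserved.

Let $L_0$ be the radical of $L$, let $m=\dim L_0$, and write $L=L_0\oplus L_1$.
Choose an orthogonal decomposition
\[
V=(L_{0,\R}^*\oplus L_{0,\R})\oplus L_{1,\R}\oplus W,\qquad j=\dim W,
\]
whose first summand is a sum of $m$ hyperbolic planes. Write $x=(a,b,z,w)$
accordingly, so that
\[
q(x)=a^tb+b^ta+q(z)+q(w).
\]
The condition $L\subset L(x)$ says that $a$ and $z$ are rational. For rational
$a,z$, let $E_{a,z}$ be the affine space with coordinates
$(b,w)\in(L^\perp)^n$, and put $\Omega_{a,z}=E_{a,z}\cap\Omega_n$. This set is
empty unless $(a,z)$ has full rank. In that case it is connected, since its
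complement is empty or has codimension $n-k+1\ge2$. Define $\Omega_{a',z'}$
in the same way.

Let $S\subset O$ be the pointwise stabilizer of $L$. It is unimodular, and it
consists of the maps
\begin{equation}\label{S}
w\mapsto hw+ta,\qquad b\mapsto b-t^*hw-\tfrac12t^*ta+\epsilon a,
\end{equation}
with $h\in O(W)$, $t\in W^m$, and $\epsilon$ an alternating $m\times m$ matrix.
Two points of $\Omega_{a,z}$ in the same $O$-orbit have the same pairings with
$L$, so they are in the same $S$-orbit. Let $dx$ be the Radon measure on
$\Omega_{a,z}$ obtained from the pull-back of $\nu$ and Haar measure on the
$S$-orbits. Lebesgue measure on $E_{a,z}$ will be written $d^0x$.

We now replace $O$ by $S$ in the expansions of Lemma \ref{coeff}. For
$\phi\in C_c(\Omega_{a,z})$ and $\Phi\in C_c^\infty(\Omega_{a',z'},\Sch(V))$,
define vectors of $H$ by
\begin{align*}
(T_L\phi)(\theta)&=\sum_{Sx:\ \theta(x)=\theta}\int_S\phi(sx)c(sx)\,ds,\\
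(T_L\Phi)(\theta')&=\sum_{Sx':\ \theta(x')=\theta'}\int_SR_{sx'}\Phi(sx')\,ds.
\end{align*}
The first map is nonzero for some $(a,z)$, by the choice of $L$. Taken over
all $(a,z)$, it is $\Gamma_P$-equivariant. The second map is
$\Gamma_1$-equivariant. The second formula also makes sense for bounded Borel
functions of compact support in $\Omega_{a',z'}\times V$, and it agrees with
the first by \eqref{Rc}.

Let $\delta:\Z^n\to\Z$ be onto, and suppose that $x(\ker\delta)$ spans $V$ for
every $x$ in the support of $\phi$. Then
\begin{equation}\label{recur}
T_L\bigl(\phi(\cdot+l\otimes\delta)\bigr)\to T_L\phi
\qquad\text{as $l\to0$ profinitely in $L$.}
\end{equation}
Indeed, $\Gamma_P$-equivariance reduces this to the case where $\delta$ is the
last coordinate, and there it follows from Proposition \ref{jacobi} and
dominated convergence. Near any given point of $\Omega_n$, a generic $\delta$
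satisfies the hypothesis.

\subsection{Homogeneity of the coefficients}

Fix $a,z,\tilde z$ with $(a,z)$ and $(a,\tilde z)$ of full rank. Call
$\lambda\in L^n$ \emph{admissible} if translation by $\lambda$ maps $E_{a,z}$
to $E_{a,\tilde z}$ and preserves $\theta$. The difference $q(x+\lambda)-q(x)$
is constant on $E_{a,z}$. Let $\mathcal E$ contain one admissible $\lambda$
for each value of this constant.

\begin{lemma}\label{homog}
For $s\in S$ and admissible $\lambda$ there is a constant $\kappa(s,\lambda)$
such that
\[
\ip{c(x)}{c(sx+\lambda)}\,dx=\kappa(s,\lambda)\,d^0x
\qquad\text{on }\Omega_{a,z}.
\]
These constants are bounded in terms of $a,z,\tilde z$.
\end{lemma}

\begin{proof}
First consider $\|c(x)\|^2dx$. By Proposition \ref{jacobi} and
$\Gamma_P$-equivariance, it is invariant under translation by
$L^\perp\otimes\delta$ on the open set where $x(\ker\delta)$ spans $V$. Near
each point this holds for $n$ independent $\delta$. As $\Omega_{a,z}$ is
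connected, the measure is a multiple of $d^0x$. The map $x\mapsto sx+\lambda$
preserves both $dx$ and $d^0x$. So by the Cauchy--Schwarz inequality, the
measure in the statement has a density with respect to $d^0x$, bounded
independently of $s$ and $\lambda$. It remains to show that the density is
constant.

If $L=0$, the density is $\SL_n(\Z)$-invariant. It is then constant by Moore's
ergodicity theorem \cite{Mo}, since $k<n$.

Let $L\ne0$, so that $n-1-m>j$. It suffices to prove invariance under
$L^\perp\otimes\delta$ for $n$ independent generic $\delta$. By equivariance
we may take $\delta$ to be the last coordinate, with $(a',z')$ and
$(a',\tilde z')$ of full rank. We may discard a Lebesgue null set of $x'$. So
we assume that $x'$ and $\tilde x'=sx'+\lambda'$ both span $V$. We also assume
that for each $r$ the map
\[
r!\,(\Z^{n-1}\cap\ker a')\to(\R^m/r!\,\Z^m)\times W,\qquad u\mapsto(b'u,w'u),
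\]
has dense image. This holds almost everywhere by Kronecker's theorem, because
the source has rank $n-1-m>j$.

Given $v\in L^\perp$, we can thus choose $u_r\in r!\,\Z^{n-1}$ such that
$x'u_r=v_r+l_r$, where $v_r\to v$ in $L^\perp$ and $l_r\to0$ profinitely in
$L$. Then $\tilde x'u_r=sv_r+(l_r+\lambda'u_r)$, and the bracket also tends to
$0$ profinitely. The maps $R=R_{x'}$ and $\tilde R=R_{\tilde x'}$ have the same
target $H_{\theta(x')}$. On it, a single element of $\Gamma_P$ carries $R\phi$
to $RD_{x'u_r}\phi$ and $\tilde R\psi$ to $\tilde RD_{\tilde x'u_r}\psi$.
Letting $r\to\infty$ and using part 3 of Proposition \ref{jacobi}, we get
\[
\ip{RD_v\phi}{\tilde RD_{sv}\psi}=\ip{R\phi}{\tilde R\psi}.
\]
Let $\mathcal B$ be a small Borel subset of the coset of $L^\perp$ with
coordinates $a_n,z_n$. Take $\phi=1_{\mathcal B}$ and
$\psi=1_{s\mathcal B+\lambda_n}$. By \eqref{Rc}, the right side is the mass of
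$\mathcal B$ for the fibre over $x'$ of our measure, and the left side is the
mass of $\mathcal B-v$. This is the required invariance.
\end{proof}

\begin{lemma}\label{product}
The map $T_L$ extends continuously to each $\Sch(E_{a,z})$, without changing
the closure of its image. For $\phi\in\Sch(E_{a,z})$ and
$\psi\in\Sch(E_{a,\tilde z})$,
\begin{equation}\label{ipf}
\ip{T_L\phi}{T_L\psi}=\sum_{\lambda\in\mathcal E}\int_S\kappa(s,\lambda)
\int\phi(x)\overline{\psi(sx+\lambda)}\,d^0x\,ds.
\end{equation}
The vectors $T_L\phi$ have class $(\ker a,j)$.
\end{lemma}

\begin{proof}
Put $J=\ker a$, which has dimension $n-m>j$. Suppose that
$\tilde x\in\Omega_{a,\tilde z}$ and $\theta(\tilde x)=\theta(x)$. On $J$, the
forms $q(\tilde w)$ and $q(w)$ differ by a rational form. By \eqref{cone}, this
difference must be zero for $x$ outside a Lebesgue null set. The rational form
$q(\tilde x)-q(x)-q(\tilde z)+q(z)$ then vanishes on $J$, so it equals
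$a^t\beta+\beta^ta$ with $\beta\in L_0^n$. Hence $q(\tilde x)=q(x+\lambda)$
for a unique $\lambda\in\mathcal E$, and $\tilde x\in Sx+\lambda$. With Lemma
\ref{homog}, this proves \eqref{ipf} for functions of compact support in
$\Omega_{a,z}$ and $\Omega_{a,\tilde z}$.

The right side of \eqref{ipf} converges absolutely for Schwartz functions. To
see this, use the coordinates \eqref{S}. The sum over $\lambda$ and the
integral over $\epsilon$ run through a coset of a closed subgroup in the
variable $b$, and leave a bound $C(1+|hw+ta|)^{-A}$, with $A$ as large as we
like. The integral over $t$ removes the components of $w$ transverse to $J$.
We are left with
\[
\int_{O(W)}\int_{W^{n-m}}(1+|w|)^{-A}(1+|hw|)^{-A}\,dw\,dh.
\]
In Cartan coordinates $t_1\ge t_2\ge\dots\ge1$ on $O(W)$, the inner integral is
$O(\prod t_i^{m-n})$, and Haar measure is $O(\prod t_i^{j-2i})\prod dt_i/t_i$.
So the integral is finite, as in \cite{Li1}. Dominated convergence gives the
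extension, the formula, and the assertion about the closure.

Finally, the spectral measure of $T_L\phi$ is absolutely continuous with
respect to the image of $d^0x$, and $q$ is a dominant polynomial map from
$E_{a,z}$ to $Z(J,j)+q(z)$. So $T_L\phi$ has class $(J,j)$.
\end{proof}

\subsection{The Lie group actions}

For $a$ of rank $m$, let $K_a\subset H$ be the closed span of the spaces
$T_L\Sch(E_{a,z})$, as $z$ varies. By \eqref{ipf}, translation in $b$ induces
a unitary action of $L_{0,\R}^n$ on $K_a$. By \eqref{recur}, this action has
pure point spectrum with rational frequencies $\alpha$. Write
\[
K_a=\bigoplus_\alpha K_y,\qquad y=(a,\alpha),
\]
and let $\Pi_y$ be the projection onto $K_y$. The map $\Pi_yT_L$ transforms by
a character under translation in $b$. So, if $\hat\phi$ is the Fourier
transform in $b$, there are continuous maps $T_{y,z}:\Sch(W^n)\to K_y$ with
\[
\Pi_yT_L\phi=T_{y,z}\,\hat\phi(\alpha,\cdot)\qquad(\phi\in\Sch(E_{a,z})).
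\]
Their images span a dense subspace of $K_y$.

The Fourier transform in $b$ is the passage to the usual mixed model of
$\omega_V$. There $y=(a,\alpha)$ is an $m$-tuple of vectors in $\R^{2n}$, and
$G$ acts linearly on $y$ and by Weil representations in $z$ and $w$. Let $Y$
be the span of $y$. Then $a$ has rank $m$ if and only if $\dim Y=m$ and $X_0$
is good for $Y$, and in that case $\ker a=X_0\cap Y^\perp$. For such $y$, the
matrix $a'$ has rank $m$ if and only if $I_0^\perp\cap Y=0$.

\begin{proposition}\label{local}
Let $y=(a,\alpha)$ be rational, with $a$ of rank $m$.
\begin{itemize}
\item[1.] There is a representation $\rho_y$ of $G_Y$ on $K_y$, of type $W$,
such that $\rho_y(g)T_{y,z}=T_{y,z}\,\omega_W(g)$ for all $z$.
\item[2.] For $\gamma\in\Gamma_P$ we have $\sigma(\gamma)K_y=K_{\gamma y}$ and
\begin{equation}\label{equiv}
\sigma(\gamma)\rho_y(g)\sigma(\gamma)^{-1}=\rho_{\gamma y}(\gamma g\gamma^{-1})
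\end{equation}
for $g\in G_Y$. If $\gamma\in\Gamma_Y\cap N$, then $K_y$ is spanned by
eigenvectors of $\sigma(\gamma)\rho_y(\gamma)^{-1}$ whose eigenvalues are roots
of unity.
\item[3.] If $I_0^\perp\cap Y=0$ and $\gamma\in\Gamma_1$, then
$\sigma(\gamma)K_y=K_{\gamma y}$, and \eqref{equiv} holds for $g=\tau_e(t)$
with $e\in I_0^\perp\cap Y^\perp$.
\end{itemize}
\end{proposition}

\begin{proof}
1. Let $e\in Y_\R^\perp$. Since $a$ has rank $m$, there is an affine map
$\beta\mapsto e(\beta)\in e+X_{0,\R}$, with $e(\alpha)=e$, such that $e(\beta)$
is orthogonal to the span of $(a,\beta)$ for all real $\beta$. Consider the
operator
\[
\hat\phi(\beta,\cdot)\longmapsto\omega_W(\tau_{e(\beta)}(t))\,\hat\phi(\beta,\cdot).
\]
It preserves each $\Sch(E_{a,z})$, is unitary on $L^2$, and commutes with
translation by $L^n$. In the mixed model $S$ acts fibrewise over $(a,\beta)$
and commutes with $G$. As $\tau_{e(\beta)}(t)$ fixes $(a,\beta)$, our operator
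commutes with $S$. So it preserves \eqref{ipf} and induces a unitary operator
on $K_a$, which sends $T_{y,z}\psi$ to $T_{y,z}\,\omega_W(\tau_e(t))\psi$. These
transvections generate $G_Y$, and so $\rho_y$ exists.

If $x\in\Omega_{a,z}$, then $w(\ker a)$ spans $W$. By Lemma \ref{product},
$K_y$ is therefore spanned by vectors $T_{y,z}\psi$ with $\psi$ compactly
supported on such $w$. Hence $\rho_y$ has type $W$.

2. By the $\Gamma_P$-equivariance of $T_L$, the operator $\sigma(\gamma)$
normalizes the translations in $b$, up to scalars, exactly as $\omega(\gamma)$
does. Therefore
$\sigma(\gamma)T_{y,z}=\chi\,T_{\gamma y,\gamma z}\,\omega_W(\gamma)$. Here
$\chi$ is the scalar contributed by the Weil representation of $L_{1,\R}$ at
the rational point $z$, and it is a root of unity.

3. Fix $a'$ and let $K'$ be the closed span of the spaces $K_{(a',a_n)}$. These
are mutually orthogonal by Lemma \ref{product}, since $\ker a$ determines
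$a_n$. For $\Phi\in C_c^\infty(\Omega_{a',z'},\Sch(V))$, dominated convergence
gives
\begin{equation}\label{cosets}
T_L\Phi=\sum_{a_n,z_n}T_L(\Phi|_{E_{a,z}})\in K'.
\end{equation}

We claim that the vectors \eqref{cosets} span a dense subspace of $K'$. If
$(a',z')$ has full rank, they approximate every vector of $T_L\Sch(E_{a,z})$:
shrink the support of $\Phi$ to a single coset, and use \eqref{ipf} to cut off
near the null set where $x'$ does not span $V$. Suppose instead that $(a,z)$
has full rank but $(a',z')$ does not. Then $z'$ maps $\ker a'$ onto a
hyperplane of $L_1$, with nonzero kernel. Choose $l\in L_1$ outside this
hyperplane and a generic $\delta$. For $r\neq0$, the first $n-1$ entries of
$(a,z-rl\otimes\delta)$ have full rank. So \eqref{recur} reduces this case to
the previous one, and the claim follows. In particular $K'$ is
$\Gamma_1$-invariant.

The Weyl operators of $L_{0,\R}^2$ in the last variable act on each
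$\Sch(E_{a,z})$ by scalars depending on $a_n$ and by translations in $b_n$. By
\eqref{cosets} they induce commuting unitary operators on $K'$, whose joint
eigenvalues are the pairs $(a_n,\alpha_n)$. The operator $\sigma(\gamma)$
permutes them as $\omega(\gamma)$ does. It also commutes with every translation
in $b'$. This is clear on the vectors $T_L\Phi$ for which both $\Phi$ and its
translate are supported in $\Omega_{a',z'}$, and these span a dense subspace.
Hence $\sigma(\gamma)\Pi_y=\Pi_{\gamma y}\sigma(\gamma)$ on $K'$.

Finally, for $e\in I_0^\perp$ the operator $\omega_W(\tau_e(t))$ acts fibrewise
over $x'$, so it preserves our space of functions $\Phi$. If also
$e\in Y^\perp$, then part 1 and \eqref{cosets} give
\[
\rho_y(\tau_e(t))\,\Pi_yT_L\Phi=\Pi_yT_L\,\omega_W(\tau_e(t))\Phi .
\]
Since $\omega_V(\gamma)$ conjugates $\omega_W(\tau_e(t))$ to
$\omega_W(\tau_{\gamma e}(t))$, we obtain \eqref{equiv}.
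\end{proof}

\section{Main theorems}

\subsection{Statements}\label{statements}

\begin{theorem}[Classification]\label{class}
Let $k<n$. The map $(Y,\rho)\mapsto\Ind_{\Gamma^Y}^\Gamma\rho$ is a bijection
from the $\Gamma$-conjugacy classes of data of degree $k$, with $\rho$
irreducible and taken up to equivalence, onto the equivalence classes of
irreducible representations of $\Gamma$ of rank $k$.

The data with $Y=0$ give exactly the representations $\pi|_\Gamma\otimes F$,
where $\pi$ is an irreducible representation of $G$ of rank $k$ and $F$ is an
irreducible representation of $\Gamma$ of finite image. The product determines
$\pi$ and $F$.
\end{theorem}

\begin{theorem}[Purity]\label{purity}
Every representation $\sigma$ of $\Gamma$ has a unique decomposition
$\sigma=\sigma_0\oplus\dots\oplus\sigma_n$ with $\sigma_k$ of pure rank $k$.
For $k<n$, the summand $\sigma_k$ is a direct sum of standard representations
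of degree $k$.
\end{theorem}

\begin{theorem}[Local rigidity]\label{open}
Let $k\le n-2$. A representation of $\Gamma$ which weakly contains a standard
representation of degree $k$ has a standard subrepresentation of degree at most
$k$. The irreducible representations of rank at most $k$ form an open subset of
the unitary dual of $\Gamma$.
\end{theorem}

All three rest on the following statement.

\begin{proposition}\label{key}
Suppose that $\Ind_\Gamma^G\sigma$ has a nonzero subrepresentation of type $V$,
with $\dim V<n$. Then $\sigma$ has a standard subrepresentation for which the
sum of $W$ and $\dim Y$ hyperbolic planes embeds in $V$.
\end{proposition}

\subsection{A consequence of bounded generation}

\begin{lemma}\label{profinite}
Let $\dim Y<n/2$, and let $f$ be a representation of $\Gamma_Y$. Suppose that
for every transvection $\tau_e(t)\in\Gamma_Y$ with $e\in Y^\perp\setminus Y$,
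the spectral measure of $f(\tau_e(t))$ is carried by roots of unity. Then $f$
is a direct sum of representations of finite image.
\end{lemma}

\begin{proof}
We claim that $\Gamma_Y$ is a finite union of sets $\gamma C_1\cdots C_r$, where
each $C_i$ is a cyclic group generated by such a transvection. Write
$Y^\perp=Y_0\oplus Y_1$, with $Y_0=Y\cap Y^\perp$. Since $\dim Y_1\ge4$,
Tavgen's theorem \cite{Ta} says that the integral symplectic group of $Y_1$ is
a finite product of cyclic root subgroups. A subgroup of finite index is
therefore covered by finitely many translates of products of conjugates of
arbitrarily small finite-index subgroups of these. A long root element is a
transvection, and a short root element is a product of two commuting ones.

The Lie algebra of the unipotent radical of $G_Y$ is spanned by the elements
$4ue=(e+u)^2-(e-u)^2$ and the central elements $uu'=u(e+u')-ue$, where
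$u,u'\in Y_0$ and $e\in Y^\perp\setminus Y$. Each is a combination of commuting
squares of vectors in $Y^\perp\setminus Y$. A Malcev basis made of such
elements handles the integral points of the radical. The claim follows.

Each $f(C_i)$ is relatively compact in the unitary group with the strong
topology. By the claim, so is $f(\Gamma_Y)$. Hence $f$ is a sum of
finite-dimensional representations. In each of them the $C_i$ have finite
image, and so does $\Gamma_Y$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

If $V=0$, then $\sigma$ has an invariant vector and we are done. Otherwise we
use the results of Section \ref{fourier}. Let $y$ be any linearly independent
$m$-tuple in $\Q^{2n}$, with span $Y$. For a good Lagrangian $X=\gamma X_0$,
with $\gamma\in\Gamma$, put
\[
K_{X,y}=\sigma(\gamma)K_{\gamma^{-1}y},\qquad
\rho_{X,y}(g)=\sigma(\gamma)\rho_{\gamma^{-1}y}(\gamma^{-1}g\gamma)\sigma(\gamma)^{-1}.
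\]
By part 2 of Proposition \ref{local}, these do not depend on the choice of
$\gamma$.

\begin{lemma}\label{glue}
The pair $(K_{X,y},\rho_{X,y})$ does not depend on $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{lagr}, it suffices to compare adjacent $X$ and $X'$. An element
of $\Gamma$ carries them to $X_0$ and $\gamma X_0$ with $\gamma\in\Gamma_1$. So
part 3 of Proposition \ref{local} shows that $K_{X,y}=K_{X',y}$, and that
$\rho_{X,y}$ and $\rho_{X',y}$ agree on $\tau_e(\R)$ for
$e\in(X+X')\cap Y^\perp$.

The space $X\cap X'\cap Y^\perp$ is nonzero and meets $Y$ trivially, so
$Y^\perp\not\subset X+X'+Y$. Take $e\in Y^\perp$ outside $X+X'+Y$. In the
sequence $X,X_e,X'_e,X'$, consecutive terms are equal or adjacent, and their
sum contains $e$. By the previous paragraph, $\rho_{X,y}$ and $\rho_{X',y}$
agree on $\tau_e(\R)$. Such $e$ are Zariski dense in $Y^\perp$, so these groups
generate $G_Y$.
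\end{proof}

We may now write $(K_y,\rho_y)$ for every $y$. Then
$\sigma(\gamma)K_y=K_{\gamma y}$ and \eqref{equiv} hold for all
$\gamma\in\Gamma$. If $y$ and $\tilde y$ have different spans, choose $X$ as in
part 1 of Lemma \ref{lagr}. By Lemma \ref{product}, the vectors of $K_y$ and
$K_{\tilde y}$ have different classes relative to $X$. So
\begin{equation}\label{orth}
K_y\perp K_{\tilde y}\qquad\text{if $y$ and $\tilde y$ have different spans.}
\end{equation}

Since $T_L\ne0$, some $K_y$ is nonzero. By \eqref{equiv}, the formula
$f(\gamma)=\sigma(\gamma)\rho_y(\gamma)^{-1}$ defines a representation of
$\Gamma_Y$ on $K_y$ which commutes with $\rho_y(G_Y)$. Every
$e\in Y^\perp\setminus Y$ lies in a good Lagrangian, so part 2 of Proposition
\ref{local} shows that $f$ satisfies the hypothesis of Lemma \ref{profinite}.
Hence there is a subgroup $\Delta$ of finite index in $\Gamma_Y$, normal in
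$\Gamma^Y$, whose fixed space $K^\circ$ under $f$ is nonzero. On $K^\circ$, the
restriction $\sigma|_\Delta$ extends to a representation of $G_Y$ of type $W$.

Let $\mathcal H_Y$ be the closed span of the spaces $\sigma(\gamma)K^\circ$ for
$\gamma\in\Gamma^Y$. As a representation of $\Delta$, it embeds in their direct
sum. So by part 1 of Lemma \ref{inter}, it also extends to a representation of
$G_Y$ of type $W$. By \eqref{orth}, the spaces $\sigma(\gamma)\mathcal H_Y$, for
$\gamma\in\Gamma/\Gamma^Y$, are mutually orthogonal. Their sum is the required
standard subrepresentation. \qed

\subsection{Proof of Theorems \ref{class} and \ref{purity}}

Let $\sigma$ have rank $k<n$. By Theorem \ref{HL} and Proposition \ref{key},
some $\sigma\otimes F$ contains a standard representation $\Sigma$ of degree at
most $k$. Then $\Sigma\otimes\overline F$ is standard of the same degree and has
a nonzero intertwiner to $\sigma$. By Lemma \ref{inter},
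\begin{equation}\label{contains}
\text{$\sigma$ has a standard subrepresentation of degree at most $k$.}
\end{equation}
Together with Proposition \ref{upper} and Lemma \ref{inter}, this shows that a
standard representation of degree $k$ has pure rank $k$. So an irreducible
representation has rank $k<n$ if and only if it is standard of degree $k$. Part
2 of Lemma \ref{inter} gives the bijection in Theorem \ref{class}.

Let $Y=0$. By \eqref{normalize}, the map
$\gamma\mapsto\rho(\gamma)\tilde\rho(\gamma)^{-1}$ is a representation of the
finite group $\Gamma/\Delta$ which commutes with $\tilde\rho(G)$. So $\rho$ is
the restriction of a representation of $G\times\Gamma/\Delta$. By part 1 of
Lemma \ref{inter}, this restriction preserves spaces of intertwiners. The last
assertions of Theorem \ref{class} follow.

For Theorem \ref{purity} and $k<n$, let $\sigma_k$ be the closed span of the
standard subrepresentations of degree $k$. By Lemma \ref{inter} and Zorn's
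lemma, the $\sigma_k$ are mutually orthogonal, and each is a direct sum of
standard representations of degree $k$. Every nonzero subrepresentation of
$\sigma_k$ contains a standard one of degree $k$ and none of another degree,
so it has rank $k$. The orthogonal complement $\sigma_n$ has no standard
subrepresentation, so it has pure rank $n$ by \eqref{contains}. Representations
of different pure ranks are disjoint, which gives uniqueness. \qed

\subsection{Proof of Theorem \ref{open}}

\begin{lemma}\label{weak}
Let $\Pi$ be a representation of $G$ which weakly contains a nonzero
representation $\pi$ of type $V$, where $k=\dim V\le n-2$. Then $\Pi$ has a
nonzero subrepresentation of rank $k$.
\end{lemma}

\begin{proof}
The group $G'=\Mp_{2n-2k}(\R)$ has property (T) \cite{BHV}, which settles the
case $k=0$. For $k>0$ we use the Mackey analysis of \cite{Ho1} and
\cite[\S5.2]{Sa}. Let $N'$ be the unipotent radical of the stabilizer of
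$\langle e_1,\dots,e_k\rangle$. Let $\mathcal U$ be a small open ball of central
characters of $N'$, consisting of nondegenerate forms isometric to $V$. By the
Stone--von Neumann theorem and the Weil representation, the ideal of
$C^*(G'\ltimes N')$ lying over $\mathcal U$ is
\[
C_0(\mathcal U)\otimes\mathcal K\otimes C^*(G'),
\]
where $\mathcal K$ is the algebra of compact operators. Its representations are
the integrals $\int^\oplus\omega_\xi\otimes\varpi_\xi$, where $\omega_\xi$ is
the Heisenberg--Weil representation with central character $\xi$ and
$\varpi_\xi$ is a representation of $G'$.

The $N$-spectrum of $\omega_\xi\otimes\varpi_\xi$ consists of the forms with
leading $k\times k$ block $\xi$ whose Schur complement lies in the spectrum of
$\varpi_\xi$ on $N\cap G'$. So the forms of rank $k$ correspond exactly to the
$G'$-invariant vectors of $\varpi_\xi$. Let $p\in C^*(G')$ be the Kazhdan
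projection. The ideal $C_0(\mathcal U)\otimes\mathcal K\otimes p$ acts
nontrivially in $\pi$, and hence in $\Pi$. Thus the $N$-spectral measure of
$\Pi$ charges the forms of rank $k$, and Theorem \ref{HL} applies.
\end{proof}

Suppose that $\sigma$ weakly contains a standard representation $\Sigma$ of
degree $k$. Choose $F$ such that $\Ind_\Gamma^G(\Sigma\otimes F)$ has a nonzero
subrepresentation of rank $k$. Induction preserves weak containment, so Lemma
\ref{weak} shows that $\sigma$ has rank at most $k$. Now \eqref{contains} gives
the first assertion. For the second, apply the first to a countable direct sum
of irreducible representations of rank greater than $k$. Such a sum has no
standard subrepresentation of degree at most $k$, so it weakly contains no
irreducible representation of rank at most $k$. \qed

\section{Comparison with the older theory}

\subsection{The real group}

By Theorem \ref{class}, a singular irreducible representation of $G$ and its
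restriction to $\Gamma$ have the same rank. So Definition \ref{rankdef} extends
Howe's definition. The irreducibility of the restriction is a case of
\cite{CS}; the new point is the converse. Combined with Theorem \ref{HL},
Theorem \ref{class} parametrizes the irreducible representations of rank $k$
with $Y=0$ by triples. A triple consists of a real quadratic space $W$ of
dimension $k$, an irreducible representation of $O(W)$, and an irreducible
representation of the profinite completion of $\Gamma$. For $k=0$ these are
the representations of finite image, and Theorem \ref{open} reduces to a
familiar consequence of property (T).

The representations with $Y\ne0$ include the quasi-regular representations
$\ell^2(\Gamma/\Gamma^Y)$, of rank $2\dim Y$. If $Y$ is isotropic of dimension
$m$, then $\Gamma^Y/\Gamma_Y=\GL_m(\Z)$, and every irreducible representation
of this group gives a datum of degree $2m$. So for $n\ge5$ the singular dual of
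$\Gamma$ is itself wild, and a classification must leave a representation of a
smaller discrete group as a parameter. Theorem \ref{class} confines this
freedom to the groups $\Gamma^Y/\Delta$, which are finite extensions of
arithmetic subgroups of $\GL_m$. They play the part of the smaller member of a
dual pair.

\subsection{Singular modular forms}

The classical theory \cite{Fr} studies holomorphic Siegel modular forms of
weight less than $n/2$ with multiplier systems of finite image. Proposition
\ref{key} shows which other unitary multiplier systems can occur.

\begin{corollary}
Let $\sigma$ be an irreducible representation of $\Gamma$, and let $0<k<n$ be
an integer. Suppose that there is a nonzero square integrable holomorphic
Siegel modular form of weight $k/2$ with multiplier system $\sigma$. Then
$\sigma\cong\pi|_\Gamma\otimes F$, where $F$ has finite image and $\pi$ is
trivial or is a unitary highest weight representation of rank at most $k$.
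\end{corollary}

\begin{proof}
The form generates in $\Ind_\Gamma^G\sigma$ the highest weight module of scalar
weight $k/2$. By \cite{KV}, this module is the space of $O(V)$-invariants in
$L^2(V^n)$ for a definite space $V$ of dimension $k$, so it has type $V$. In
Proposition \ref{key} we must then have $Y=0$ and $W$ definite. The irreducible
representations of definite type $W$ are theta lifts from the compact group
$O(W)$, and these are highest weight representations \cite{KV}.
\end{proof}

\end{document}
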